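\documentclass[12pt]{article}
\usepackage{amsfonts, amssymb, amsmath}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\pf}{\noindent\emph{Proof:} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Testing conditions, Dini kernels and the boundedness of Calder\'on-Zygmund
operators on non-homogeneous spaces without geometric doubling}
\author{Claude}
\date{Autonomous unpublished manuscript}
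\maketitle

\begin{abstract}
Let $\mu$ be an upper doubling measure on a separable metric space. We prove
that the truncations of a singular integral with a Dini kernel are uniformly
bounded on $L^2(\mu)$ if and only if they and their transposes satisfy an
$L^1$ testing condition on balls. The space is not assumed to be geometrically
doubling, no constant depends on an ambient dimension, and the Dini condition
cannot be weakened. The same hypotheses give the weak type $(1,1)$ estimate,
a Cotlar inequality, weighted estimates, boundedness from $L^\infty$ into the
regularized BMO space and from the Hardy space into $L^1$, and boundedness of
commutators. In place of dyadic cubes, the proof uses the martingales of a
Markov chain built from the dominating function of $\mu$.
\end{abstract}

\tableofcontents

\section{Introduction}

Calder\'on-Zygmund theory has two tasks: to decide when a singular integral is
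bounded on $L^2$, and to derive further estimates from that bound. For measures
on $\mathbb R^d$ with $\mu(B(x,r))\le r^n$, both were carried out by Nazarov,
Treil and Volberg \cite{NTV1,NTV2} and by Tolsa \cite{T1}. Hyt\"onen \cite{Hy}
proposed a metric framework with two axioms. The measure is \emph{upper
doubling}, that is, dominated on balls by a doubling function $\la(x,r)$. The
space is \emph{geometrically doubling}, that is, each ball is covered by a
bounded number of balls of half the radius.

In this framework Bui and Duong \cite{BD} considered an $L^2$ bounded operator
with a H\"older kernel. They showed that it maps $L^\infty$ into RBMO and
$H^1_{at}$ into $L^1$, is of weak type $(1,1)$, and obeys a Cotlar inequality.
For homogeneous $\la$ they also bounded its commutators with RBMO functions.
Related and later results, all for geometrically doubling spaces, can be found
in \cite{HLYY,FYY,LMY,VZ}.

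The $L^2$ bound itself is the subject of the $T1$ and $Tb$ theorems. The one
for Hyt\"onen's framework is due to Hyt\"onen and Martikainen \cite{HM}.
Recently Merlo, Mourgoglou and Puliatti \cite{MMP} obtained a very general local
version for measures of polynomial growth. Both works assume geometric doubling
and H\"older kernels. In general metric spaces one has the weak type theory of
\cite{NTV1}, which starts from the $L^2$ bound, and a restricted $T1$ theorem
of Bramanti \cite{Br} for bounded spaces and essentially bounded $T1$, $T^t1$.
As for the modulus of continuity $\omega$ of the kernel, Grau de la Herr\'an
and Hyt\"onen \cite{GH} proved the non-homogeneous $T1$ theorem on $\mathbb R^d$
when $\int_0^1\omega(t)(1+\log\frac1t)^{1/2}\frac{dt}t<\infty$. Li \cite{Li} has
now removed the logarithm in the case of Lebesgue measure.

We weaken three hypotheses of \cite{BD} at once. Geometric doubling is dropped,
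H\"older continuity is replaced by the Dini condition, and $L^2$ boundedness is
replaced by testing on balls. For any upper doubling measure on any separable
metric space we obtain the following.
\begin{enumerate}[(i)]
\item The truncations $T_\ep$ are uniformly bounded on $L^2(\mu)$ if and only
if, for some fixed $\kappa\ge2$,
$$
\sup_{\ep>0}\int_B\big(|T_\ep\chi_B|+|T^t_\ep\chi_B|\big)\,d\mu\le A\mu(\kappa B)
\quad\text{for all balls }B.
$$
One may test on accretive functions instead of $1$, use BMO and weak
boundedness conditions, or test only on a fixed fraction of each doubling ball.
See Theorem \ref{main}.
\item For every modulus which is not Dini, (i) fails, even for Lebesgue
measure on the line. See Proposition \ref{sharp}.
\item Under the conditions in (i), the maximal operator $T_*$ is of weak type
$(1,1)$ and is bounded on $L^p$, $1<p<\infty$, also with weights. See Theorems
\ref{cotlar} and \ref{main}.
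\item The operator maps $L^\infty$ into RBMO, with exponential integrability,
and $H^1_{at}$ into $L^1$. See Theorems \ref{rbmo} and \ref{hardy}.
\item Its commutators are bounded on $L^p$ for all symbols with exponentially
integrable oscillation. On geometrically doubling spaces these include the RBMO
functions. See Theorem \ref{comm}.
\end{enumerate}
The main result is (i). To our knowledge it is new for Dini kernels even for
non-doubling measures on $\mathbb R^d$, and it is new for H\"older kernels when
geometric doubling fails. For $\mu(B(x,r))\le r^n$ on $\mathbb R^d$ the constants
do not depend on $d$, and the theorem holds equally in a separable Banach space.

Let us comment on the method. The proofs of the $Tb$ theorems in
\cite{NTV2,HM,MMP} rely on random dyadic cubes, whose construction uses geometric
doubling. We use instead the Markov semigroup whose jump kernel is roughly
$d(x,y)^{-1/2}\la(x,d(x,y))^{-1}$. Its Dirichlet form controls the pieces of the
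singular integral, and upper doubling alone shows that it rarely moves a point
far. No heat kernel bounds are needed.

Several ingredients are borrowed. Representing a semigroup by reversed
martingales is Rota's idea (see \cite{St}), and martingales adapted to an
accretive function come from \cite{CJS}. A different, semigroup based, $T1$
theorem for doubling spaces is in \cite{Be}. To reach the Dini class we follow
Li \cite{Li} in splitting each piece of the operator into four terms, subtracting
paraproducts, and grouping scales in blocks of length $2^k$. Suppressed kernels
are due to Nazarov, Treil and Volberg. For their use in testing theorems and for
the good $\la$ method with big pieces, see \cite{T2,HN,MMT}. Section 3 adapts
arguments of \cite{NTV1,HLYY,BD}.

\section{Upper doubling spaces, doubling balls and Dini kernels}

\subsection{The space and its doubling balls}

Throughout, $(X,d)$ is a separable metric space. A ball $B=B(x_B,r_B)$ is open
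and comes with a centre and a radius. The Borel measure $\mu$ is upper doubling:
there is a Borel function $\la:X\times(0,\infty)\to(0,\infty)$, non-decreasing
in $r$, such that
$$
\mu(B(x,r))\le\la(x,r),\qquad \la(x,2r)\le C_\la\la(x,r),
$$
and $\la(x,r)\le C_\la\la(y,r)$ whenever $d(x,y)\le r$. This is the setting of
\cite{BD} without geometric doubling.

We fix $\kappa\ge2$. The constants implicit in $\ls$, $\approx$ and $O(\cdot)$
depend only on $C_\la$, $\kappa$ and the numerical constants in the hypotheses
at hand. They never depend on a truncation parameter. Unless stated otherwise,
operators act on the class $L^\infty_b$ of bounded Borel functions with bounded
support, and estimates in $L^p$, $p<\infty$, extend by density.

By the $5r$-covering lemma \cite[Theorem 1.2]{He}, any family of balls with
bounded radii has a disjoint, hence countable, subfamily whose $5$-fold dilates
cover its union. Therefore
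$$
Mf(x)=\sup_{r>0}\frac1{\mu(B(x,10r))}\int_{B(x,r)}|f|\,d\mu\qquad(0/0=0)
$$
is of weak type $(1,1)$. Since $Mf\le\|f\|_\infty$, it is bounded on $L^s$ and
$L^{s,\infty}$ for $1<s<\infty$. Also $\int_{B(x,r)}|f|\,d\mu\ls\la(x,r)Mf(x)$.

Put $\sigma=10\kappa$ and $\beta=2C_\la^{1+\log_2\sigma}$. We call a ball
\emph{doubling} if $0<\mu(\sigma B)\le\beta\mu(B)$. Separability gives
$\mu(X\setminus\supp\mu)=0$.

\begin{lem}\label{doub}
Let $x\in\supp\mu$ and $B_k=B(x,\sigma^k)$, $k\in\mathbb Z$. Then $B_k$ is
doubling for arbitrarily large $k$. If no $B_k$ with $l<k<m$ is doubling, then
$$
\int_{B_m\setminus B_l}\frac{|f(z)|}{\la(x,d(x,z))}\,d\mu(z)\ls Mf(x).
$$
\end{lem}
\pf Let $\theta_k=\mu(B_k)/\la(x,\sigma^k)\in(0,1]$. If $B_k$ is not doubling,
then $\theta_k\le\theta_{k+1}/2$. This gives the first claim. The integral over
$B_k\setminus B_{k-1}$ is $\ls\theta_{k+1}Mf(x)$, and
$\sum_{k=l+1}^{m}\theta_{k+1}\le3$. \qed

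\subsection{Calder\'on-Zygmund operators}

A \emph{modulus} is a non-decreasing subadditive function $\omega$ on
$[0,\infty)$ with $\omega(0)=\omega(0+)=0$. It is \emph{Dini} if
$\int_0^1\omega(t)\,dt/t<\infty$. A Borel function $K$ defined off the diagonal
of $X\times X$ is a \emph{Dini kernel} if, for such an $\omega$,
\begin{align}
|K(x,y)|&\le\frac{C_K}{\la(x,d(x,y))},\label{size}\\
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|&\le
\frac{C_K}{\la(x,d(x,y))}\,\omega\Big(\frac{d(x,x')}{d(x,y)}\Big),\label{smooth}
\end{align}
the latter whenever $d(x,x')\le d(x,y)/2$. We may and do assume $\omega(t)\ge t$.
Constants may depend on $C_K$ and on $\int_0^1\omega(t)\,dt/t$. Set
$$
T_rf(x)=\int_{d(x,y)\ge r}K(x,y)f(y)\,d\mu(y),\qquad T_*f=\sup_{r>0}|T_rf|.
$$
The operators $T^t_r$ and $T^t_*$ correspond to the Dini kernel $K(y,x)$.

A \emph{Calder\'on-Zygmund operator} with kernel $K$ is a bounded operator $T$ on
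$L^2(\mu)$ with $Tf(x)=\int K(x,y)f(y)\,d\mu(y)$ for $f\in L^\infty_b$ and a.e.\
$x\notin\supp f$. We call $K$ \emph{truncated} if it vanishes when $d(x,y)<\ep$,
for some $\ep>0$. In that case we put $K(x,x)=0$, and $T$ denotes the integral
operator $T_\ep$.

\begin{lem}\label{far}
\begin{enumerate}[(i)]
\item For fixed $\Lambda>1$ we have
$\int_{r\le d(x,z)\le\Lambda r}|K(x,z)f(z)|\,d\mu(z)\ls Mf(x)$.
\item If $y\in B=B(x,s)$ and $r>0$, then
$$|T_r(f\chi_{X\setminus2B})(y)-T_{\max(r,2s)}f(x)|\ls Mf(x).$$
\item If $d(x,y)\le r$, then $|T_rf(x)-T_rf(y)|\ls\|f\|_\infty$.
\end{enumerate}
\end{lem}
\pf Part (i) follows from (\ref{size}). In (ii) let $r'=\max(r,2s)$. By
(\ref{smooth}),
$$
\int_{d(x,z)\ge r'}|K(y,z)-K(x,z)||f(z)|\,d\mu(z)\ls\sum_{k\ge1}\omega(2^{-k})Mf(x)\ls Mf(x).
$$
The two domains of integration in (ii) differ by points $z\notin2B$ with
$r'/2\le d(x,z)\le2r'$. There $|K(y,z)|\ls1/\la(x,r')$, and (ii) follows. For
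(iii), use (ii) with $s=2r$, and then (i) at $x$ and at $y$. \qed

Let $\eta(t)=\min(1,(3-t)_+)$. For a $1$-Lipschitz function $\Phi\ge0$, define
the suppressed kernel
$$
K^\Phi(x,y)=K(x,y)\,\eta\Big(\frac{\Phi(x)+\Phi(y)}{d(x,y)}\Big).
$$

\begin{lem}\label{supp}
$K^\Phi$ is a Dini kernel, with constants independent of $\Phi$. It equals
$K(x,y)$ if $d(x,y)\ge2\Phi(x)$, and
$$
|T^\Phi_rf(x)-T_{\max(r,2\Phi(x))}f(x)|\ls Mf(x).
$$
\end{lem}
\pf Let $q(x,y)$ be the argument of $\eta$, and let $d(x,x')\le d(x,y)/2$.
Either $q(x,y)$ and $q(x',y)$ are both at least $3$, or they differ by at most
$8d(x,x')/d(x,y)$. This gives (\ref{smooth}) for $K^\Phi$. If $d(x,y)\ge2\Phi(x)$,
then $q\le2$. If $d(x,y)\le\Phi(x)/3$, then $q\ge3$. Now use Lemma
\ref{far}(i). \qed

For the constant function $\Phi=\ep$ we write $K^{(\ep)}$ and $T^{(\ep)}$. This
kernel is truncated, and
\begin{equation}\label{trunc}
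T^{(\ep)}_rf=T_rf\quad(r\ge\ep),\qquad |T^{(\ep)}_rf-T_\ep f|\ls Mf\quad(r\le\ep).
\end{equation}

\section{Cotlar inequality and the weak type $(1,1)$ estimate}

In this section $T$ is either a Calder\'on-Zygmund operator or the integral
operator of a truncated Dini kernel.

\begin{lem}\label{point}
For $x\in\supp\mu$ and $r>0$ there is a doubling ball $B=B(x,s)$, $s>r$, such
that $|T_rf(x)-T_{2s}f(x)|\ls Mf(x)$ and
$$
|T_{2s}f(x)|\le|Tf(y)|+|T(f\chi_{2B})(y)|+CMf(x)\quad\text{for a.e. }y\in B.
$$
\end{lem}
\pf Take the first doubling ball $B(x,\sigma^k)$ with $\sigma^k>r$, and apply
Lemmas \ref{doub} and \ref{far}. \qed

\begin{thm}\label{cotlar}
If $T$ is of weak type $(q,q)$, where $q\in\{1,2\}$, then
$$
T_*f\ls\big(M|Tf|^{1/2}\big)^2+\big(M|f|^q\big)^{1/q}\quad\text{on }\supp\mu.
$$
In particular $T_*$ is of weak type $(q,q)$.
\end{thm}
\pf Take square roots in Lemma \ref{point} and average over $y\in B$. Since $B$
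is doubling, the mean of $|Tf|^{1/2}$ is $\ls M(|Tf|^{1/2})(x)$. By Kolmogorov's
inequality, the mean of $|T(f\chi_{2B})|^{1/2}$ is
$$
\ls\Big(\frac1{\mu(B)}\int_{2B}|f|^q\,d\mu\Big)^{1/(2q)}\ls\big(M|f|^q(x)\big)^{1/(2q)}.
$$
The last claim follows because $M$ is bounded on $L^{2q,\infty}$. \qed

\begin{prop}\label{weak}
If $K$ is truncated and $T$ is bounded on $L^2(\mu)$, then $T_*$ is of weak type
$(1,1)$.
\end{prop}
\pf By Theorem \ref{cotlar}, $T^t_*$ is of weak type $(2,2)$, and it suffices to
show that $T$ is of weak type $(1,1)$. Let $\nu=\sum_{i=1}^nc_i\delta_{y_i}$ with
$c_i\ne0$. Put $m=\sum|c_i|$ and $T\nu=\sum c_iK(\cdot,y_i)$. We claim that
$\mu\{|T\nu|>1\}\ls m$. We may assume $\mu(X)>m$.

Choose inductively radii $\rho_i\ge0$ and numbers $t_i\in[0,1]$ such that
$$
e_i=\Big(1-\sum_{l<i}e_l\Big)\big(\chi_{\{d(\cdot,y_i)<\rho_i\}}
+t_i\chi_{\{d(\cdot,y_i)=\rho_i\}}\big)
$$
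has integral $|c_i|$. Then $e=\sum e_i$ satisfies $0\le e\le1$ and $\int e\,d\mu=m$.
Moreover $e=1$ on $U=\bigcup_iB(y_i,\rho_i)$, so $\mu(U)\le m$.

Let $F$ be a bounded Borel subset of $\{|T\nu|>1\}\setminus U$. Choose $h$ with
$|h|=\chi_F$ and $hT\nu=|T\nu|\chi_F$. Since $h$ vanishes on $B(y_i,\rho_i)$,
Lemma \ref{far}(iii) gives $|T^th(y_i)|\le T^t_*h(z)+C$ whenever
$d(z,y_i)\le\rho_i$. (This is trivial if $\rho_i=0$.) Hence
$$
\mu(F)\le\sum_i|c_i||T^th(y_i)|\le\int(T^t_*h+C)\,e\,d\mu\ls\big(m\mu(F)\big)^{1/2}+m,
$$
where the last step uses the weak type $(2,2)$ bound. The claim follows, and by
homogeneity $\mu\{|T\nu|>t\}\ls m/t$ for all $t>0$.

Given $f\in L^\infty_b$, partition its support into countably many Borel sets of
diameter at most $1/k$. Keep finitely many which carry all but $1/k$ of
$\|f\|_1$, and replace $f\,d\mu$ on each by a point mass with the same integral.
The resulting measures $\nu_k$ have total variation at most $\|f\|_1$. Each
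$K(x,\cdot)$ is bounded and uniformly continuous, so $T\nu_k\to Tf$ pointwise.
Fatou's lemma finishes the proof. \qed

\section{A Markov chain and its martingales}

In this section $\mu(X)=1$, an integer $N\ge1$ is fixed, indices run from $0$ to
$N$, and all functions are bounded. No constant depends on $N$.

\subsection{The chain}

Define symmetric kernels
$$
J_j(x,y)=\frac{\chi_{\{d(x,y)<4^{j+1}\}}}{\la(x,4^j)+\la(y,4^j)},\qquad
J=\frac1{2C_\la^2}\sum_{j=0}^N2^{-j}J_j.
$$
Then $\int J_j(x,y)\,d\mu(y)\le C_\la^2$ and $\int J(x,y)\,d\mu(y)\le1$. Put
\begin{gather*}
\LL h(x)=\int J(x,y)(h(x)-h(y))\,d\mu(y),\\
\En(h)=\langle\LL h,h\rangle=\frac12\iint J(x,y)|h(x)-h(y)|^2\,d\mu(y)\,d\mu(x).
\end{gather*}
The operator $I-\LL$ is given by a Markov kernel which is symmetric with respect
to $\mu$. So $0\le\LL\le2$ on $L^2(\mu)$, and
$e^{-t\LL}=e^{-t}\sum_kt^k(I-\LL)^k/k!$ is also a symmetric Markov kernel.

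Let $Y_0,\dots,Y_N$ be the Markov chain in which $Y_0$ has law $\mu$ and the step
from $Y_n$ to $Y_{n+1}$ has kernel $e^{-2^n\LL}$. Put $P_n=e^{-(2^n-1)\LL}$. Each
$Y_n$ has law $\mu$, and $(Y_0,Y_n)$ has the symmetric law $d\mu(x)P_n(x,dy)$.

The $\sigma$-algebras $\F_n$ generated by $Y_n,\dots,Y_N$ decrease with $n$. Let
$\E_n$ be the corresponding conditional expectations. For a function $h$ on $X$
write
$$
h^\circ=h(Y_0),\qquad\osc_m(h)=\|h(Y_0)-h(Y_m)\|_2.
$$
By the Markov property and symmetry, $\E_nh^\circ=(P_nh)(Y_n)$. Finally, set
$$
\omega_j(x,y)=\omega\big(\min(1,4^{-j}d(x,y))\big),\qquad
\Omega_l=\omega(2^{-l})+2^{-l/4}.
$$
The sequence $\Omega_l$ decreases. By the Dini condition and Cauchy condensation,
\begin{equation}\label{cond}
\sum_{k\ge0}2^k\Omega_{2^k-1}\ls\sum_{l\ge0}\Omega_l\ls1.
\end{equation}

\begin{lem}\label{chain}
We have $\osc_m(h)^2\le2^{m+1}\En(h)$. Moreover, for $m\le j$ and all $x\in X$,
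$$
\int\omega_j(x,y)^2P_m(x,dy)\ls\Omega_{j-m}^2.
$$
\end{lem}
\pf The first claim holds because $\osc_m(h)^2=2\langle(I-P_m)h,h\rangle$ and
$I-P_m\le2^m\LL$. For the second, let $\rho>0$ and $\phi=\min(1,d(x,\cdot)/\rho)$.
At every point,
$$
|\LL\phi|\ls\sum_j2^{-j}\min(1,4^j/\rho)\ls\rho^{-1/2}.
$$
Since $\phi(x)=0$ and $\phi-e^{-t\LL}\phi=\int_0^te^{-s\LL}\LL\phi\,ds$, we get
$$
P_m(x,\{y:d(x,y)\ge\rho\})\le P_m\phi(x)\ls2^m\rho^{-1/2}.
$$
Take $\rho=4^j2^{-l}$ with $l=j-m$. The right side is then $2^{-l/2}$, while
$\omega_j(x,y)\le\omega(2^{-l})$ for $d(x,y)<\rho$. \qed

\subsection{Adapted martingales and paraproducts}

Fix $\delta>0$. A Borel function $b$ is \emph{accretive} if $|b|\le1$ and
$\operatorname{Re}b\ge\delta$. For accretive $b_1$ define
$$
E_n\xi=\frac{\E_n(b_1^\circ\xi)}{\E_nb_1^\circ},\qquad
\Delta_n=E_n-E_{n+1}\ \ (n<N),\qquad\Delta_N=E_N.
$$
Define $E_n'$ and $\Delta_n'$ in the same way from an accretive $b_2$.

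We have $E_0=I$, $E_nE_m=E_{\max(n,m)}$ and $|E_n\xi|\le\delta^{-1}\E_n|\xi|$.
The operator $E_n$ fixes $\F_n$-measurable functions and commutes with
multiplication by them. It is symmetric for the bilinear pairing
$\E[b_1^\circ\xi\zeta]$. The next two lemmas are standard \cite{CJS}; we include
the short proofs.

\begin{lem}\label{carl}
Suppose that $c_n\ge0$ and $\E_k\sum_{n<k}c_n\le\Gamma^2$ for all $k\le m$. If each
$\xi_k$ is $\F_k$-measurable, then
$\E\sum_{n<m}c_n|\xi_{n+1}|^2\le\Gamma^2\,\E\max_{k\le m}|\xi_k|^2$.
\end{lem}
\pf For $t>0$ let $\tau$ be the largest $k\in[1,m]$ with $|\xi_k|^2>t$, and put
$\tau=0$ if there is none. Then $\{\tau=k\}\in\F_k$. Hence
$$
\E\sum_{n<m}c_n\chi_{\{|\xi_{n+1}|^2>t\}}\le\E\sum_{n<\tau}c_n\le\Gamma^2\,\mathbb P(\tau>0).
$$
Integrate in $t$. \qed

\begin{lem}\label{square}
$\sum_n\|\Delta_n\xi\|_2^2\approx\|\xi\|_2^2$. Consequently
$\|E_n\xi-E_m\xi\|_2^2\approx\sum_{n\le l<m}\|\Delta_l\xi\|_2^2$ for $n\le m$.
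\end{lem}
\pf For $n<N$,
$$
|\Delta_n\xi|\ls|(\E_n-\E_{n+1})(b_1^\circ\xi)|
+|(\E_n-\E_{n+1})b_1^\circ|\,|\E_{n+1}(b_1^\circ\xi)|.
$$
Use orthogonality for the first term. For the second, use Lemma \ref{carl} with
$\Gamma=1$ and Doob's inequality. This proves the upper bound. The lower bound
follows from the upper bound for $\bar\xi$ and from
$$
\delta\|\xi\|_2^2\le|\E[b_1^\circ\xi\bar\xi]|
=\Big|\sum_n\E[b_1^\circ\,\Delta_n\xi\,\Delta_n\bar\xi]\Big|.
$$
For the last claim, apply the first to $(E_n-E_m)\xi$. \qed

\begin{lem}\label{para}
Let $m'\le m$. Suppose that $\int|a(x)-a(y)|^2P_k(x,dy)\le\Gamma^2$ for all
$x\in X$ and $k\le m$. Then
$$
\Big|\sum_{m'\le n<m}\E\big[b_2^\circ\,a^\circ\,E_{n+1}\xi\,\Delta_n'\zeta\big]\Big|
\ls\Gamma\|\xi\|_2\Big(\sum_{m'\le n<m}\|\Delta'_n\zeta\|_2^2\Big)^{1/2}.
$$
\end{lem}
\pf Since $E_{n+1}\xi$ is $\F_{n+1}$-measurable, we may replace $a^\circ$ by
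$\Delta_n'a^\circ$ in the $n$th term. If $H\in\F_k$ and $n<k\le m$, then
$$
\chi_H\Delta_n'a^\circ=\Delta_n'\big(\chi_H(a(Y_0)-a(Y_k))\big).
$$
Lemma \ref{square} therefore gives
$\E\big[\chi_H\sum_{n<k}|\Delta_n'a^\circ|^2\big]\ls\Gamma^2\mathbb P(H)$. Now apply
the Cauchy-Schwarz inequality, Lemma \ref{carl} with $c_n=|\Delta_n'a^\circ|^2$,
and Doob's inequality. \qed

The next lemma carries the martingale back to $X$.

\begin{lem}\label{smoothing}
Let $F_n=E_nf^\circ$ and $\alpha_n=\|\Delta_nf^\circ\|_2$. Define $u_n$ on $X$ by
$u_n^\circ=\E[F_n\,|\,Y_0]$. Then $u_0=f$, and
$$
\|F_n-u_n^\circ\|_2\le\alpha_n,\qquad2^n\En(u_n)\ls\alpha_n^2.
$$
\end{lem}
\pf We have $F_n=f_n(Y_n)$ with $f_n=P_n(b_1f)/P_nb_1$, and so $u_n=P_nf_n$. If
$n<N$, then $F_{n+1}$ is a function of $Y_{n+1}$. Therefore
$$
\alpha_n^2\ge\big\|F_n-\E[F_n\,|\,Y_{n+1}]\big\|_2^2
=\langle(I-e^{-2^{n+1}\LL})f_n,f_n\rangle.
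$$
The inequality between the outer terms also holds for $n=N$, because
$\alpha_N=\|f_N\|_2$. On the other hand,
$$
\|F_n-u_n^\circ\|_2^2=\langle(I-P_n^2)f_n,f_n\rangle,\qquad
2^n\En(u_n)=\langle2^n\LL P_n^2f_n,f_n\rangle.
$$
For $0\le s\le2$ we have $1-e^{-(2^{n+1}-2)s}\le1-e^{-2^{n+1}s}$ and
$2^nse^{-(2^{n+1}-2)s}\le e^4(1-e^{-2^{n+1}s})$. The spectral theorem completes
the proof. \qed

\section{The $Tb$ theorem}

\subsection{The case of bounded truncations}

\begin{thm}\label{bounded}
Let $X$ be bounded and let $K$ be a truncated Dini kernel. Suppose that $b_1,b_2$
are accretive, and that $T_*b_1\le A$ and $T^t_*b_2\le A$ everywhere on $X$. Then
$\|T\|_{L^2(\mu)\to L^2(\mu)}\ls1$.
\end{thm}
\pf Rescaling $d$, $\mu$, $\la$ and $K$, we may assume that $\mu(X)=1$ and that
$K(x,y)=0$ for $d(x,y)<1$. Take $N\ge1$ with $4^N\ge\operatorname{diam}X$, and use
the notation of Section 4.

\medskip\noindent{\bf Step 1: the pieces of the operator.}
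Let $\varphi(t)=\min(1,(2-t)_+)$ and
$$
K_j(x,y)=K(x,y)\big(\varphi(4^{-j}d(x,y))-\varphi(4^{1-j}d(x,y))\big).
$$
Then $K=\sum_{j=0}^NK_j$, and $K_j$ is supported where
$4^{j-1}\le d(x,y)\le2\cdot4^j$. For all $x,x',y$,
\begin{equation}\label{Kj}
|K_j|\ls J_j,\qquad
|K_j(x,y)-K_j(x',y)|\ls\omega_j(x,x')\big(J_j(x,y)+J_j(x',y)\big).
\end{equation}
Indeed, the second estimate follows from the first if $d(x,x')\ge4^{j-2}$.
Otherwise it follows from (\ref{size}) and (\ref{smooth}). Define
$$
S_jh(x)=\int K_j(x,y)b_1(y)h(y)\,d\mu(y),\qquad a_j=S_j1,\qquad R_jh=S_jh-a_jh.
$$
Since $\sum_{j\le n}a_j=\int_1^2(T_1b_1-T_{4^ns}b_1)\,ds$, we have
\begin{equation}\label{partial}
\Big|\sum_{j\le n}a_j\Big|\le2A\qquad(0\le n\le N).
\end{equation}
We claim that, for $m\le j$,
\begin{gather}
\osc_m(S_jh)\ls\Omega_{j-m}\|h\|_2,\qquad
\sup_x\int|a_j(x)-a_j(y)|^2P_m(x,dy)\ls\Omega_{j-m}^2,\label{Sj}\\
\|R_jh\|_2^2\ls2^j\En(h),\qquad
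\osc_m(R_jh)^2\ls\Omega_{j-m}^2\,2^j\En(h).\label{Rj}
\end{gather}
To see this, put
$$
Wh(x)=\int J_j(x,y)|h(y)|\,d\mu(y),\qquad Vh(x)=\int J_j(x,y)|h(y)-h(x)|\,d\mu(y).
$$
The Cauchy-Schwarz inequality gives $\|Wh\|_2\ls\|h\|_2$ and
$\|Vh\|_2^2\ls2^j\En(h)$. By (\ref{Kj}),
$$
|S_jh(x)-S_jh(x')|\ls\omega_j(x,x')\big(Wh(x)+Wh(x')\big).
$$
So (\ref{Sj}) follows from Lemma \ref{chain} and the symmetry of $(Y_0,Y_m)$.
Next, $|R_jh|\ls Vh$, and
\begin{align*}
R_jh(x)-R_jh(x')={}&\int\big(K_j(x,y)-K_j(x',y)\big)b_1(y)\big(h(y)-h(x)\big)\,d\mu(y)\\
&+a_j(x')\big(h(x')-h(x)\big).
\end{align*}
This is $\ls\omega_j(x,x')(Vh(x)+Vh(x'))+|h(x)-h(x')|$ in absolute value. Lemma
\ref{chain} and the inequality $2^{m-j}\le\Omega_{j-m}^2$ give (\ref{Rj}).

\medskip\noindent{\bf Step 2: the decomposition.}
Let $f,g$ be bounded, with $\|f\|_2=\|g\|_2=1$. Put
$\BB_j(f,g)=\int b_2\,g\,S_jf\,d\mu$. Since $1/b_1$ and $1/b_2$ are bounded, it
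suffices to prove $|\sum_j\BB_j(f,g)|\ls1$.

Let $F_n,u_n,\alpha_n$ be as in Lemma \ref{smoothing}. Let $G_n,v_n,\alpha_n'$ be
the corresponding objects for $g$ and $b_2$. By Lemma \ref{square},
$\sum\alpha_n^2+\sum\alpha_n'^2\ls1$. For $n\le m$ and any $h$,
\begin{equation}\label{lift}
\int b_2h(v_n-v_m)\,d\mu=\E\big[b_2^\circ h^\circ(G_n-G_m)\big].
\end{equation}
Subtracting $h(Y_m)$ from $h^\circ$ does not change the right side. Hence
\begin{equation}\label{cancel}
\Big|\int b_2h(v_n-v_m)\,d\mu\Big|\le\osc_m(h)\,\|G_n-G_m\|_2.
\end{equation}
Write $\tilde u_n=(u_n+u_{n+1})/2$ and $\tilde v_n=(v_n+v_{n+1})/2$. Telescoping
gives
$$
\BB_j(f,g)=\BB_j(u_N,v_N)+\BB_j(f-u_j,g-v_j)+I_j+I_j',
$$
where
\begin{align*}
I_j&=\BB_j(u_j,g-v_j)+\sum_{j\le n<N}\BB_j(\tilde u_n,v_n-v_{n+1}),\\
I_j'&=\BB_j(f-u_j,v_j)+\sum_{j\le n<N}\BB_j(u_n-u_{n+1},\tilde v_n).
\end{align*}
Interchanging $(K,b_1,f)$ with $(K^t,b_2,g)$ turns $I_j'$ into $I_j$, so we need
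not treat $I_j'$. The first term is controlled by (\ref{partial}), (\ref{Rj})
and Lemma \ref{smoothing}:
$$
\Big|\sum_j\BB_j(u_N,v_N)\Big|\ls\Big(\|u_N\|_2+\sum_j2^{(j-N)/2}\alpha_N\Big)\|v_N\|_2\ls1.
$$

For fixed $j$ let $m_k=m_k(j)=\max(0,j+1-2^k)$, $k\ge0$. The \emph{blocks}
$[m_{k+1},m_k)$ with $m_k>0$ partition $[0,j)$, and for these $j-m_k=2^k-1$. We
consider only such $k$. Put
$$
D_{jk}=\Big(\sum_{n=m_{k+1}}^j\alpha_n^2\Big)^{1/2},\quad
D_{jk}'=\Big(\sum_{n=m_{k+1}}^j\alpha_n'^2\Big)^{1/2},\quad
\Theta_{jk}=\Omega_{2^k-1}D_{jk}D_{jk}'.
$$
For fixed $k$, each $n$ occurs for at most $2^{k+1}$ values of $j$. So
(\ref{cond}) yields
\begin{equation}\label{blocks}
\sum_{j,k}\Theta_{jk}\ls\sum_k2^k\Omega_{2^k-1}\ls1.
\end{equation}
By Lemma \ref{square}, $\|u_n-u_l\|_2\le\|F_n-F_l\|_2\ls D_{jk}$ whenever
$n,l\in[m_{k+1},j]$. The same holds for $v_n$ and $G_n$ with $D_{jk}'$.

\medskip\noindent{\bf Step 3: the terms $\BB_j(f-u_j,g-v_j)$.}
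Telescoping $\BB_j(u_{m_k}-u_j,v_{m_k}-v_j)$ in $k$, we write this term as
$$
\sum_k\Big(\BB_j(u_{m_{k+1}}-u_j,\,v_{m_{k+1}}-v_{m_k})
+\BB_j(u_{m_{k+1}}-u_{m_k},\,v_{m_k}-v_j)\Big).
$$
By (\ref{cancel}) and (\ref{Sj}), the first summand is $O(\Theta_{jk})$. So is
the second, by the transposed estimates. Now sum using (\ref{blocks}).

\medskip\noindent{\bf Step 4: the terms $I_j$.}
For $0\le n<N$ put
$$
\pi_{jn}=\E\big[b_2^\circ\,a_j^\circ\,F_{n+1}(G_n-G_{n+1})\big].
$$
Lemma \ref{para}, applied to $a=\sum_ja_j$ with $\Gamma=4A$, gives
$|\sum_{j,n}\pi_{jn}|\ls1$. It remains to bound $\sum_j(I_j-\sum_n\pi_{jn})$.

First consider the pairs with $j\le n$. For fixed $n$, (\ref{lift}) gives
$$
\sum_{j\le n}\big(\BB_j(\tilde u_n,v_n-v_{n+1})-\pi_{jn}\big)
=\E\big[b_2^\circ Z_n(G_n-G_{n+1})\big],
$$
where
$$
Z_n=\sum_{j\le n}(R_j\tilde u_n)^\circ+(\tilde u_n^\circ-F_{n+1})\sum_{j\le n}a_j^\circ.
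$$
By (\ref{Rj}) and Lemma \ref{smoothing},
$\|R_j\tilde u_n\|_2\ls2^{(j-n)/2}(\alpha_n+\alpha_{n+1})$ and
$\|\tilde u_n^\circ-F_{n+1}\|_2\le\alpha_n+\alpha_{n+1}$. With (\ref{partial}) we
get $\|Z_n\|_2\ls\alpha_n+\alpha_{n+1}$. These pairs therefore contribute
$\ls\sum_n(\alpha_n+\alpha_{n+1})\alpha_n'\ls1$.

For the pairs with $n<j$, split $g-v_j$ along the blocks. In view of
(\ref{blocks}), it suffices to prove, for $m=m_k$ and $m'=m_{k+1}$, that
\begin{equation}\label{goal}
\Big|\BB_j(u_j,v_{m'}-v_m)-\sum_{m'\le n<m}\pi_{jn}\Big|\ls\Theta_{jk}.
\end{equation}
Use (\ref{lift}) and write
$$
(S_ju_j)^\circ=(R_ju_j)^\circ+a_j^\circ\big(u_j(Y_0)-u_j(Y_m)\big)+a_j^\circ\,u_j(Y_m).
$$
By (\ref{Rj}) and Lemmas \ref{chain} and \ref{smoothing}, both $\osc_m(R_ju_j)$
and $\osc_m(u_j)$ are $\ls\Omega_{j-m}\alpha_j$. Hence the first two terms
contribute $O(\Theta_{jk})$; here we use (\ref{cancel}) for the first and
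$|a_j|\ls1$ for the second.

Let $\xi=u_j(Y_m)-F_{m'}$. For $m'\le n<m$ we have $E_{n+1}\xi=u_j(Y_m)-F_{n+1}$.
So the contribution of the third term, minus $\sum_{m'\le n<m}\pi_{jn}$, equals
$$
\sum_{m'\le n<m}\E\big[b_2^\circ\,a_j^\circ\,E_{n+1}\xi\,\Delta_n'g^\circ\big].
$$
Moreover,
$$
\|\xi\|_2\le\osc_m(u_j)+\|u_j^\circ-F_j\|_2+\|F_j-F_{m'}\|_2\ls D_{jk}.
$$
By (\ref{Sj}) and the monotonicity of $\Omega_l$, Lemma \ref{para} applies to
$a_j$ with $\Gamma\ls\Omega_{j-m}$. It bounds the last sum by $C\Theta_{jk}$. This
proves (\ref{goal}) and the theorem. \qed

\subsection{Big pieces and a good $\la$ inequality}

We return to a general space $X$.

\begin{defn}
The kernel $K$ satisfies the \emph{weak testing condition} if there are
$A,\gamma,\delta>0$ with the following property. For each doubling ball $B$ there
are accretive functions $b_1,b_2$, which may depend on $B$, such that the set
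$$
G_B=\{x\in B:\ T_*(b_1\chi_{2B})(x)+T^t_*(b_2\chi_{2B})(x)\le A\}
$$
has measure at least $\gamma\mu(B)$.
\end{defn}

\begin{lem}\label{piece}
Let $K$ be truncated and satisfy the weak testing condition. For every doubling
ball $B$ and $t>0$,
$$
\mu\{x\in G_B:\ T_*(f\chi_{2B})(x)>t\}\ls\frac1t\int_{2B}|f|\,d\mu.
$$
\end{lem}
\pf Let $\Phi=\operatorname{dist}(\cdot,G_B)$. Given $x\in X$ and $r>0$, put
$r'=\max(r,2\Phi(x))$ and choose $x_0\in G_B$ with $d(x,x_0)\le r'$. By Lemmas
\ref{supp} and \ref{far}(iii),
$$
|T^\Phi_r(b_1\chi_{2B})(x)|\le|T_{r'}(b_1\chi_{2B})(x_0)|+C\le A+C.
$$
The same holds for the transpose and $b_2$. The metric space $2B$, with the
restrictions of $\mu$ and $\la$, is upper doubling with the same constant. On this
space we may apply Theorem \ref{bounded} to $K^\Phi$, and then Proposition
\ref{weak}. Thus $T^\Phi_*$ is of weak type $(1,1)$ on $2B$. Finally,
$K^\Phi(x,\cdot)=K(x,\cdot)$ for $x\in G_B$. \qed

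For $1<q<\infty$, let $\mathcal A_q$ be the class of weights $0<w<\infty$ such that
$$
\Big(\int_Bw\,d\mu\Big)\Big(\int_Bw^{-1/(q-1)}\,d\mu\Big)^{q-1}\le[w]\,\mu(2B)^q
\quad\text{for all balls }B.
$$
Such classes were studied on $\mathbb R^d$ in \cite{HY}. They contain $w=1$. Write
$w(H)=\int_Hw\,d\mu$. H\"older's inequality and the condition for $5B$ give
\begin{equation}\label{weight}
\Big(\frac1{\mu(10B)}\int_B|f|\,d\mu\Big)^q\le\frac{[w]}{w(5B)}\int_B|f|^qw\,d\mu.
\end{equation}
By the covering lemma, $M$ is of weak type $(q,q)$ with respect to $w\,d\mu$. Hence
it is bounded on $L^p(w)$ for $p>q$.

\begin{prop}\label{goodl}
Let $K$ be truncated and satisfy the weak testing condition. If $1<q<p<\infty$ and
$w\in\mathcal A_q$, then $\|T_*f\|_{L^p(w)}\ls\|f\|_{L^p(w)}$.
\end{prop}
\pf Let $0<h<t$ and $E=\{x\in\supp\mu:\ T_*f(x)>t+h,\ Mf(x)\le ch\}$, where $c>0$
is a small constant independent of $t$ and $h$. We claim that
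\begin{equation}\label{gl}
w(E)\le C_0\,w\{|T_*f-t|<h\}.
\end{equation}

For $x\in E$ let $\rho=\sup\{r:|T_rf(x)|>t\}$. This number is positive, and it is
bounded on bounded subsets of $E$. Some ball $B(x,\sigma^k)$ with $\sigma^k\le\rho$
is doubling. Otherwise Lemmas \ref{doub} and \ref{far}(i) would give
$|T_rf(x)-T_{2\rho}f(x)|\ls ch$ for all $r\le\rho$, and so $T_*f(x)\le t+h$.

Let $B_x=B(x,s)$ be the largest such ball. By the same lemmas, $T_rf(x)$ varies by
$O(ch)$ as $r$ ranges over $[s/2,2\rho]$. This range contains $2s$, a value $r$
with $|T_rf(x)|>t$, and the value $2\rho$. Since $|T_rf(x)|\le t$ for $r>\rho$, we
obtain $\sup_{r\ge2s}|T_rf(x)|=t+O(ch)$. For small $c$, Lemma \ref{far}(ii) now
gives
$$
|T_*(f\chi_{X\setminus2B_x})(y)-t|\le h/4\qquad(y\in B_x).
$$
Therefore $|T_*f-t|<h$ on the set
$$
H_x=\{y\in G_{B_x}:\ T_*(f\chi_{2B_x})(y)\le h/2\}.
$$
By Lemma \ref{piece},
$$
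\mu(G_{B_x}\setminus H_x)\ls h^{-1}\mu(20B_x)Mf(x)\ls c\,\mu(B_x).
$$
Thus $\mu(H_x)\ge\gamma\mu(B_x)/2$ if $c$ is small. Applying (\ref{weight}) to
$\chi_{H_x}$, we get $w(5B_x)\ls w(H_x)$. Any bounded subset of $E$ is covered by
balls $5B_{x_i}$ with the $B_{x_i}$ disjoint. Its $w$-measure is then
$\ls\sum_iw(H_{x_i})$, which proves (\ref{gl}).

Next, $Q=\|T_*f\|_{L^p(w)}^p$ is finite. Indeed, let $B_0=B(x_0,R)$ contain
$\supp f$ and have positive measure. Since $K$ is truncated, on $\supp\mu$ we have
$$
T_*f(x)\le\frac{C_1}{\la(x,R+d(x,x_0))}\le C_2M\chi_{B_0}(x),
$$
with constants depending on $f$ and on the truncation.

Take $h=\theta t$ in (\ref{gl}) and integrate against $pt^{p-1}\,dt$. This gives
$$
(1+\theta)^{-p}Q\le C_0\big((1-\theta)^{-p}-(1+\theta)^{-p}\big)Q
+(c\theta)^{-p}\|Mf\|_{L^p(w)}^p.
$$
For small $\theta$, the first term on the right is absorbed by the left side. \qed

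\subsection{Characterizations of $L^2$ boundedness}

\begin{thm}\label{main}
Let $\mu$ be an upper doubling measure on a separable metric space, let $K$ be a
Dini kernel, and let $\kappa\ge2$. The following are equivalent.
\begin{enumerate}[(a)]
\item $\sup_{\ep>0}\|T_\ep\|_{L^2(\mu)\to L^2(\mu)}<\infty$.
\item There are accretive $b_1,b_2$ and a constant $A$ such that, for all balls $B$
and all $\ep>0$,
$$
\int_B\big(|T_\ep(b_1\chi_B)|+|T^t_\ep(b_2\chi_B)|\big)\,d\mu\le A\mu(\kappa B).
$$
\item There are accretive $b_1,b_2$ and a constant $A$ such that, for all balls $B$
and all $\ep>0$, each of
\begin{gather*}
\inf_{c\in\mathbb C}\int_B|T_\ep(b_1\chi_{2B})-c|\,d\mu,\qquad
\inf_{c\in\mathbb C}\int_B|T^t_\ep(b_2\chi_{2B})-c|\,d\mu,\\
\Big|\int_Bb_2\,T_\ep(b_1\chi_B)\,d\mu\Big|
\end{gather*}
is at most $A\mu(\kappa B)$.
\item $K$ satisfies the weak testing condition.
\item $T_*$ and $T^t_*$ are of weak type $(1,1)$.
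\end{enumerate}
If they hold, then $T_*$ is bounded on $L^p(w)$ whenever $1<q<p<\infty$ and
$w\in\mathcal A_q$. In particular it is bounded on $L^p(\mu)$ for $1<p<\infty$.

All bounds depend only on $C_\la$, $C_K$, $\int_0^1\omega(t)\,dt/t$, $\kappa$, the
constants in the assumed condition, and, where relevant, $p$, $q$ and $[w]$.
\end{thm}

By Lemma \ref{far}(ii), the part of $b_1$ outside $2B$ contributes only a bounded
oscillation on $B$. So (c) is the familiar requirement that $T_\ep b_1$ and
$T_\ep^tb_2$ lie in BMO, together with the weak boundedness property.

\medskip
\pf With $b_1=b_2=1$, condition (a) implies (b) and (c) by the Cauchy-Schwarz
inequality, and (e) implies (d).

We show below that each of (b), (c), (d) implies the weak testing condition for
$K^{(\ep)}$, uniformly in $\ep$. Propositions \ref{goodl} and \ref{weak} then give
uniform $L^p(w)$ and weak type $(1,1)$ bounds for $T^{(\ep)}_*$, and likewise for
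the transposed kernel. By (\ref{trunc}), $\sup_{r\ge\ep}|T_rf|\le T_*^{(\ep)}f$.
Letting $\ep\to0$ yields (a), (e) and the weighted bounds.

If (d) holds, the required condition follows at once from (\ref{trunc}). Assume
(b) or (c). By (\ref{trunc}), the same inequalities hold with $T=T^{(\ep)}$ in
place of $T_\ep$ and with a larger $A$. We first show that, for every doubling
ball $B$,
\begin{equation}\label{test}
\int_{\frac32B}|T(b_1\chi_{2B})|\,d\mu\ls\mu(B).
\end{equation}
Under (b), apply the hypothesis to $2B$. Under (c), apply the hypothesis to $2B$
and note that $T(b_1\chi_{4B\setminus2B})=O(1)$ on $\frac32B$. This gives a
constant $c$ with $\int_{\frac32B}|T(b_1\chi_{2B})-c|\,d\mu\ls\mu(B)$. For
$1\le t\le3/2$, accretivity and the last bound in (c) for the ball $tB$ give
$$
\delta|c|\mu(B)\le\Big|c\int_{tB}b_2\,d\mu\Big|
\ls\mu(B)+\int_{tB}\int_{2B\setminus tB}|K^{(\ep)}(x,y)|\,d\mu(y)\,d\mu(x).
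$$
The set of $t$ with $x\in tB$ and $y\notin tB$ has length at most $d(x,y)/r_B$. So
the mean over $t$ of the double integral is
$$
\ls\int_{2B}\int_{0<d(x,y)<4r_B}\frac{d(x,y)}{r_B\,\la(x,d(x,y))}\,d\mu(y)\,d\mu(x)\ls\mu(B).
$$
Thus $|c|\ls1$, and (\ref{test}) follows.

Now fix a doubling ball $B$ and let $f=b_1\chi_{2B}$. For $x\in B\cap\supp\mu$ and
$r>0$, let $B'=B(x,s)$ be the ball given by Lemma \ref{point} for $K^{(\ep)}$. If
$s\ge r_B/2$, then $|T^{(\ep)}_{2s}f(x)|\ls1$ by Lemma \ref{far}(i). Otherwise
$B'\subset\frac32B$ and $f\chi_{2B'}=b_1\chi_{2B'}$. In that case we average the
inequality of Lemma \ref{point} over $B'$ and use (\ref{test}) for $B'$. In both
cases we obtain
$$
T^{(\ep)}_*f(x)\ls1+M\big(\chi_{\frac32B}Tf\big)(x).
$$
By (\ref{test}) and the weak type of $M$, we have $T^{(\ep)}_*f\ls1$ on $B$ outside
a set of measure at most $\mu(B)/4$. The same argument applies to the transpose
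and $b_2$. This is the weak testing condition with $\gamma=1/2$. \qed

\subsection{Sharpness of the Dini condition}

The following example is elementary and may well be known.

\begin{prop}\label{sharp}
Let $\omega$ be a modulus with $\int_0^1\omega(t)\,dt/t=\infty$. On $\mathbb R$, with
Lebesgue measure and $\la(x,r)=2r$, there is a kernel which satisfies (\ref{size}),
(\ref{smooth}) and conditions (b), (c), (d) of Theorem \ref{main}, but not (a).
\end{prop}
\pf Let $K(x,y)=k(x-y)$ with $k=ms$, where
$$
m(x)=\omega(1/|x|)/|x|,\qquad s(x)=\chi_{\{|x|\ge\pi\}}\sin x.
$$
Condition (\ref{size}) is clear. Let $|h|\le|x|/2$. In checking (\ref{smooth}) we
may assume $|x|\ge2$, since otherwise $k(x)=k(x+h)=0$. The function $s$ is bounded
and Lipschitz, so subadditivity gives
$$
|k(x+h)-k(x)|\le m(x)\min(2,|h|)+|m(x+h)-m(x)|\ls\frac{\omega(|h|/|x|)}{|x|}.
$$
Since $m$ decreases on $(0,\infty)$, the integrals of $k$ over intervals are
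uniformly bounded. Hence $T_*\chi_I=T_*^t\chi_I\ls1$ for every interval $I$. This
gives (b), (c) and (d) with $b_1=b_2=1$. On the other hand, for
$f_R(x)=R^{-1/2}e^{ix}\chi_{[0,R]}(x)$ we have $\|f_R\|_2=1$ and
$$
|\langle T_1f_R,f_R\rangle|=2\int_\pi^Rm(u)\Big(1-\frac uR\Big)\sin^2u\,du.
$$
This tends to infinity with $R$, because $m$ decreases and
$\int_\pi^\infty m(u)\,du=\infty$. \qed

\section{Endpoint estimates and commutators}

In this section $T$ is a Calder\'on-Zygmund operator with a Dini kernel $K$. If we
start from a kernel satisfying one of the conditions of Theorem \ref{main}, then
the results apply to the operators $T^{(\ep)}$, uniformly in $\ep$. They also apply
to every weak limit of $T_\ep$ as $\ep\to0$.

\begin{prop}\label{ops}
The kernel of $T$ satisfies the conditions of Theorem \ref{main}, and
$|Tf|\le T_*f+C|f|$ a.e. Thus $T$ is of weak type $(1,1)$, and it is bounded on
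$L^p(w)$ for $1<q<p<\infty$ and $w\in\mathcal A_q$.
\end{prop}
\pf By Theorem \ref{cotlar}, $T_*$ and $T_*^t$ are of weak type $(2,2)$. This
implies (d). Let $T_0$ be a weak operator limit of $T_\ep$ along a sequence
$\ep\to0$. Then $|T_0f|\le T_*f$ a.e.

The bounded operator $S=T-T_0$ satisfies $\chi_{X\setminus F}S\chi_F=0$ for bounded
closed sets $F$. By inner regularity, the same holds for all Borel sets. So $S$
commutes with multiplication by characteristic functions. It is therefore
multiplication by a function bounded by $\|S\|$. \qed

\subsection{Boundedness from $L^\infty$ into RBMO}

For balls $B\subset S$ put, as in \cite{BD},
$$
K_{B,S}=1+\int_{r_B\le d(z,x_B)\le r_S}\frac{d\mu(z)}{\la(x_B,d(z,x_B))}.
$$
The norm $\|g\|_{\rm RBMO}$ is the infimum of all $L$ for which there are numbers
$g_B$ with
$$
\int_B|g-g_B|\,d\mu\le L\mu(2B),\qquad|g_B-g_S|\le LK_{B,S}\quad(B\subset S).
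$$
Let $\|g\|_{\exp}$ be the infimum of all $L$ for which there are numbers $g_B$ with
$$
\int_B\exp(|g-g_B|/L)\,d\mu\le2\mu(2B)\quad\text{for all balls }B.
$$
On a geometrically doubling space, the John-Nirenberg inequality
\cite[Proposition 6.1]{Hy} states that
$\mu\{x\in B:|g-g_B|>t\}\le2\mu(2B)e^{-ct/\|g\|_{\rm RBMO}}$. On such a space,
therefore, $\|g\|_{\exp}\le C\|g\|_{\rm RBMO}$. Since we cannot use this inequality,
we estimate both norms.

\begin{thm}\label{rbmo}
For $f\in L^\infty_b$ we have $\|Tf\|_{\rm RBMO}+\|Tf\|_{\exp}\ls\|f\|_\infty$.
\end{thm}
\pf Let $\|f\|_\infty=1$ and $g_B=T_{2r_B}f(x_B)$. By Lemma \ref{far}(ii),
$Tf-g_B=T(f\chi_{2B})+O(1)$ a.e.\ on $B$. The transpose $T^t$ is of weak type
$(1,1)$, so interpolation and duality give $\|T\|_{L^p\to L^p}\ls p$ for $p\ge2$.
Hence
$$
\int_B|Tf-g_B|^k\,d\mu\le(Ck)^k\mu(2B)\qquad(k=1,2,\dots).
$$
This gives the first RBMO condition. Summing the exponential series gives
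$\|Tf\|_{\exp}\ls1$.

Let $B\subset S$. By Lemma \ref{far}(iii), $g_S=T_{2r_S}f(x_B)+O(1)$. If
$r_B\le r_S$, then $|g_B-g_S|\ls K_{B,S}$ by (\ref{size}) and Lemma \ref{far}(i). If
$r_B>r_S$, the inclusion $B\subset S$ shows that no point $z$ has
$2r_S\le d(z,x_B)<r_B$. In that case $|g_B-g_S|\ls1$ by Lemma \ref{far}(i). \qed

\subsection{Boundedness on the Hardy space}

An \emph{atomic block} is a function $h=\sum_jc_ja_j$ with $\int h\,d\mu=0$, where
each $a_j$ vanishes outside a ball $B_j$, all $B_j$ lie in one ball $B$, and
$\|a_j\|_\infty\le(\mu(2B_j)K_{B_j,B})^{-1}$. Put $|h|_{H^1}=\sum|c_j|$. The space
$H^1_{at}(\mu)$ consists of the sums of blocks $h_i$ with $\sum|h_i|_{H^1}<\infty$,
with the infimum of this sum as norm \cite{T1,BD}.

\begin{thm}\label{hardy}
$T$ is bounded from $H^1_{at}(\mu)$ into $L^1(\mu)$.
\end{thm}
\pf The operator $T$ extends continuously from $L^1$ to $L^{1,\infty}$, and all the
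series above converge in $L^1$. So it suffices to consider one block $h$. By
(\ref{smooth}) and $\int h\,d\mu=0$,
$$
\int_{X\setminus2B}|Th|\,d\mu\ls\|h\|_1\le\sum|c_j|.
$$
The $L^2$ bound gives $\int_{2B_j}|Ta_j|\,d\mu\ls\mu(2B_j)\|a_j\|_\infty\le1$.
Finally, (\ref{size}) gives
$\int_{2B\setminus2B_j}|Ta_j|\,d\mu\ls K_{B_j,B}\|a_j\|_1\le1$. Summing over $j$
completes the proof. \qed

\subsection{Commutators}

We use the conjugation method of Coifman, Rochberg and Weiss \cite{CRW}.

\begin{thm}\label{comm}
For $1<p<\infty$, the commutator $[b,T]f=bTf-T(bf)$ satisfies
$$
\|[b,T]f\|_{L^p(\mu)}\ls\|b\|_{\exp}\|f\|_{L^p(\mu)}.
$$
\end{thm}
\pf We may assume that $b$ is real and $\|b\|_{\exp}<1$. Let $q=(1+p)/2$ and
$s_0=\min(1,q-1)$. For real $s$ with $|s|\le s_0$, the definition of $\|b\|_{\exp}$
shows that $e^{sb}\in\mathcal A_q$, with $[e^{sb}]\le2^q$.

Let $f,g\in L^\infty_b$ vanish where $|b|$ exceeds some constant. Such functions are
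dense in $L^p$ and in $L^{p'}$. The function
$$
\Psi(z)=\int g\,e^{zb}\,T(e^{-zb}f)\,d\mu
$$
is entire. Proposition \ref{ops}, with $w=e^{p(\operatorname{Re}z)b}$, gives
$|\Psi(z)|\ls\|f\|_p\|g\|_{p'}$ for $|z|\le s_0/p$. Since
$\Psi'(0)=\int g\,[b,T]f\,d\mu$, the theorem follows from Cauchy's estimate. \qed

\begin{rem}
{\rm We have not extended the duality and interpolation theorems of \cite{BD} for
RBMO beyond geometrically doubling spaces. Our test functions are bounded and
pointwise accretive. Under geometric doubling and H\"older regularity, weaker
assumptions on the test functions are allowed in \cite{HM,MMP}, and we make no claim
about those in the present setting.}
\end{rem}

\end{document}
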